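\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\id{\mathrm{id}}
\def\ev{\mathrm{ev}}
\def\omax{\otimes_{\max}}
\def\K{\mathcal K}
\def\E{\mathcal E}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\N{\mathbb N}

\begin{document}

\title{Fredholm modules and the failure of excision in $K$-homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{19K33, 19K35, 46L80, 22D55}
\keywords{$K$-homology, category of Fredholm modules, excision, universal coefficient theorem, property (T)}

\begin{abstract}
For a separable $C^*$-algebra $B$, Kasparov's functor $KK(-,B)$ is shown to be
half-exact only if it is identically zero. The same is true of agreement with
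$E$-theory and of the universal coefficient theorem. In particular
$K$-homology has none of these three properties: an extension of one
contractible $C^*$-algebra by another can have uncountable $K$-homology.
\end{abstract}

\maketitle

\section*{Introduction}

The $K$-theory of $C^*$-algebras is half-exact on all short exact sequences.
For the dual theory, the $K$-homology $K^0(X)=KK(X,\C)$, the excision theorem
requires the quotient map to have a completely positive contractive section
\cite{kas1,cusk}. It is a basic question whether this hypothesis is needed.
A companion question is whether $K$-homology is computed from $K$-theory by the
universal coefficient theorem (UCT) of \cite{rs} for every separable
$C^*$-algebra.

We answer both questions, for the coefficient algebra $\C$ and for every other
separable coefficient algebra. We construct an extension $Z$ of a contractible
$C^*$-algebra by a contractible ideal such that, for separable $B$,
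$$
KK(Z\omax B,B)=0\quad\Longleftrightarrow\quad KK(B,B)=0.
$$

We recall the closest earlier work. G.~Skandalis proved that the bivariant UCT
can fail \cite{sk1} and that Kasparov's bifunctor is not exact \cite{sk2}. The
half-exact substitute for $KK$ is the $E$-theory of N.~Higson and A.~Connes
\cite{hig2,cohi}. Skandalis's arguments show that a certain morphism is not a
$KK$-equivalence. They therefore give a failure for \emph{some} coefficient
algebra, produced from the example itself. As far as we know, the case of a
coefficient algebra prescribed in advance has remained undecided, even for
$B=\C$.

S.~Wassermann \cite{was} used the finite-dimensional representations of a group
with property~(T) to obtain non-invertible extensions by the compact
operators. V.~Manuilov and K.~Thomsen \cite{mt2} obtained in this way an
extension which is not invertible up to homotopy. These results concern the
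semigroup of all extensions rather than the $K$-homology group. Kazhdan
projections in tensor products also underlie \cite{hls}, and representations
of Kazhdan groups in corona algebras are the main tool of \cite{far,fasz}.

Section \ref{seq} is phrased in terms of T.~Kandelaki's description \cite{kan} of $KK$-groups
as $K$-groups of the category of Fredholm modules, which develops the duality
of W.~Paschke \cite{pas}. Its useful feature is that a $KK$-class becomes an
element of the endomorphism algebra of a single object. In \cite{kan} this is
used to prove excision for sequences with a completely positive section. Here
it is used in one step. Excision for all sequences would produce too many
classes: uncountably many of them would lie on one object, where they must
accumulate.

Three further ideas are borrowed. The vanishing argument in Lemma
\ref{unitary} is Wassermann's. Playing an uncountable family of expanders
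against separability goes back to M.~Junge and G.~Pisier \cite{jp}. The
accumulation argument of Section \ref{seq} is close in spirit to
M.~Dadarlat's study of the topology of Kasparov groups \cite{dad}. The step
which reaches scalar coefficients is to adjoin to Wassermann's representation
a commuting isometry, so that the Kazhdan projections acquire Fredholm
indices.

\section{The main theorem and a plan of its proof}\label{main}

We first fix notation and list the known results to be used. Unless stated
otherwise, $C^*$-algebras are complex, trivially graded and separable. The
sign $\otimes$ denotes the minimal tensor product, and $\K$ the compact
operators on $\ell^2$. We put
$$
CX=\{f\in C([0,1],X):f(0)=0\},\qquad SX=\{f\in CX:f(1)=0\},
$$
and $c_0(X)=c_0(\N,X)$ with $\N=\{1,2,\dots\}$.

The Kasparov product is written as a composition, so $x\circ y$ means first
$y$, then $x$. A $*$-homomorphism and its class are denoted by the same
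letter, and $K_0(X)=KK(\C,X)$. In $KK$-theory we identify $X\otimes M_d$ and
$X\otimes\K$ with $X$. The $K$-groups of a separable $C^*$-algebra are
countable.

The functor $KK(-,B)$ is \emph{half-exact} if
$KK(X/J,B)\to KK(X,B)\to KK(J,B)$ is exact for every closed ideal $J$ in every
separable $X$.

\begin{enumerate}
\item[(K1)] Let $p:X\to Y$ be a $*$-homomorphism with mapping cone
$C_p=\{(x,g)\in X\oplus CY:g(1)=p(x)\}$. Then
$KK(Y,B)\to KK(X,B)\to KK(C_p,B)$ is exact \cite{cusk}.

\item[(K2)] $KK(\bigoplus_kX_k,B)=\prod_kKK(X_k,B)$ for countable $c_0$-sums
\cite[19.7.1]{bla}. Hence a $c_0$-sum of $*$-homomorphisms which are
$KK$-equivalences is a $KK$-equivalence.

\item[(K3)] The functors $-\otimes D$ and $-\omax D$ extend to additive
functors $z\mapsto z\otimes1_D$ on $KK$. For a $*$-homomorphism
$\rho:D\to D'$ one has
$$
(\id\otimes\rho)\circ(z\otimes1_D)=(z\otimes1_{D'})\circ(\id\otimes\rho).
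$$
This follows from the universal property of $KK$ \cite{hig1}. The same holds
for $-\omax D$ in $E$-theory \cite{hig2,cohi}.

\item[(K4)] There are a separable $C^*$-algebra $qX$ and a $*$-homomorphism
$\varepsilon:qX\to X$ which is a $KK$-equivalence, such that
$\varphi\mapsto\varphi\circ\varepsilon^{-1}$ is a bijection from the homotopy
classes of $*$-homomorphisms $qX\to Y\otimes\K$ onto $KK(X,Y)$ \cite{cun}.
\end{enumerate}

\subsection{On the category $Rep(X,B)$}

Following \cite{kan}, an object of $Rep(X,B)$ is a pair $(\E,\varphi)$, where
$\E$ is a countably generated Hilbert $B$-module and
$\varphi:X\to\mathcal L(\E)$ is a $*$-homomorphism. A morphism
$(\E,\varphi)\to(\E',\varphi')$ is an adjointable operator $f$ such that
$f\varphi(x)-\varphi'(x)f$ is compact for all $x\in X$. Write $D_\varphi$ for
the endomorphism algebra of $(\E,\varphi)$.

A unitary $U\in D_\varphi$ determines the class $[U]\in KK(X,B)$ of the
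Kasparov module
$$
\Bigl(\E\oplus\E,\ \varphi\oplus\varphi,\
\begin{pmatrix}0&U^*\\U&0\end{pmatrix}\Bigr),
$$
and $[UU']=[U]+[U']$. By \cite{kan}, the group $KK(X,B)$ is the direct limit
of the groups $K_1(D_\varphi)$ over the objects, ordered by the existence of
isometries.

Our main result is the following.

\begin{theorem}\label{A}
There is a short exact sequence of separable $C^*$-algebras
\begin{equation}\label{ext}
0\to CI\to Z\to CY\to0,
\end{equation}
whose ideal and quotient are cones, with the following properties.
\begin{enumerate}
\item If $B$ is separable and $KK(Z\omax B,B)=0$, then $KK(B,B)=0$.
\item The group $K^0(Z)$ is uncountable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{B}
For a separable $C^*$-algebra $B$ the following are equivalent.
\begin{enumerate}
\item $KK(-,B)$ is half-exact.
\item $KK(X,B)\to E(X,B)$ is an isomorphism for every separable $X$.
\item The UCT holds for the pair $(X,B)$ for every separable $X$.
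\item $KK(B,B)=0$.
\end{enumerate}
In particular, (1), (2) and (3) all fail for $K$-homology.
\end{corollary}

\begin{proof}
If (4) holds, then $1_B=0$ both in $KK$ and in $E$, so all the groups in
(1)--(3) vanish.

Conversely, the maximal tensor product is exact. So $X=Z\omax B$ is an
extension of a contractible algebra by a contractible ideal. Since $K$-theory
and $E$-theory are half-exact and homotopy invariant, $K_*(X)=0$ and
$E(X,B)=0$. Each of (1), (2), (3) therefore forces $KK(X,B)=0$, and Theorem
\ref{A} gives (4).
\end{proof}

The same method applies to a classical algebra, and to inductive limits.

\begin{theorem}\label{C}
\begin{enumerate}
\item Let $\Gamma$ be a discrete group with property (T) which has infinitely
many inequivalent finite-dimensional irreducible unitary representations, for
example $SL_3(\Z)$. Let $B$ be separable with $K_j(B)\neq0$. Then some
homomorphism $K_0(C^*(\Gamma))\to K_j(B)$ is induced neither by an element of
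$KK_j(C^*(\Gamma),B)$ nor by an element of $E_j(C^*(\Gamma),B)$.
\item There is an inductive system $(T_N)$ of separable $C^*$-algebras such
that the map $K^1(\varinjlim T_N)\to\varprojlim K^1(T_N)$ is not surjective.
Thus the Milnor $\varprojlim^1$-sequence fails for $K$-homology.
\end{enumerate}
\end{theorem}

\textit{Plan of the proof.} Let $D$ be a separable $C^*$-algebra with
finite-dimensional representations $\rho_n:D\to M_{d_n}$, $n\in\N$. A class
$y\in KK(B,B\otimes D)$ has the \emph{slices}
$$
y(n)=(\id\otimes\rho_n)\circ y\in KK(B,B).
$$
In Section \ref{seq} we use the category $Rep(B,B\otimes D)$ to show that the
slices cannot run through all sequences of $0$'s and $1_B$'s, unless $1_B=0$.

In Section \ref{con} we construct an extension $0\to I\to T\to A\to0$ with
$K_0(I)=\bigoplus_n\Z$ and a single unitary $w\in A\otimes D$. The $n$-th
slice of $w$ has index $-1$ in the $n$-th summand of $K_0(I)$ and index $0$ in
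the others. The algebra $Z$ is obtained from this extension by two cone
constructions.

In Section \ref{tra} we assume that $KK(Z\omax B,B)=0$. Then every sequence
of $0$'s and $1$'s, viewed as a $K$-homology class of $I$, has a boundary over
$A$ with coefficients in $B$. Pairing these boundaries with $w$ produces all
the sequences of slices excluded in Section \ref{seq}. Theorem \ref{C} is
proved in Section \ref{ind}.

\begin{remark}
The separability of $B$ cannot be dropped. For the Calkin algebra $Q$ there is
a natural isomorphism $KK(SX,Q)\simeq E(X,\C)$ \cite{mt1}. Hence $KK(-,Q)$ is
half-exact and nonzero.
\end{remark}

\begin{remark}
Corollary \ref{B} shows that the restriction to sequences with a completely
positive section in the excision theorem of \cite{kan} cannot be removed for
any separable $B$ with $KK(B,B)\ne0$. Our algebras are not nuclear, and we
make no claim about the UCT problem for nuclear $C^*$-algebras.
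\end{remark}

\section{Some remarks on sequences of Fredholm modules}\label{seq}

We need to know that the direct limit describing $KK(X,B)$ is attained at one
object. This is a consequence of K.~Thomsen's theorem on absorbing
representations.

\begin{lemma}\label{one}
For separable $X$ and $B$ there is an object $(\E,\sigma)$ of $Rep(X,B)$ such
that every element of $KK(X,B)$ equals $[U]$ for some unitary
$U\in D_\sigma$.
\end{lemma}

\begin{proof}
Let $H_B$ be the standard Hilbert $B$-module. By \cite[Theorems 2.7 and
3.2]{tho} there is a representation $\varphi:X\to\mathcal L(H_B)$ with the
following property. Every element of $KK(X,B)$ is the class of the Kasparov
module defined by $\varphi^n$ and an operator $v\in M_n(D_\varphi)$, for some
$n$, where $v$ is unitary modulo the ideal of those $f$ for which
$f\varphi^n(X)$ consists of compact operators.

We may take $\|v\|\le1$. Then
$$
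U=\begin{pmatrix}v&(1-vv^*)^{1/2}\\-(1-v^*v)^{1/2}&v^*\end{pmatrix}
$$
is a unitary which commutes with $\varphi^n\oplus0$ modulo compact operators.
It defines the same class as $v$, because
$(U-v\oplus0)(\varphi^n(x)\oplus0)$ is compact for every $x$. Take
$\sigma=\varphi^\infty\oplus0$ on $H_B^\infty\oplus H_B^\infty$, and extend
$U$ by the identity on the remaining summands. This adds a degenerate module.
\end{proof}

Let $\pi_k:c_0(B)\to B$ denote the $k$-th coordinate.

\begin{lemma}\label{swindle}
Suppose that there is $x\in KK(B,c_0(B))$ with $\pi_k\circ x=1_B$ for all
$k$. Then $1_B=0$.
\end{lemma}

\begin{proof}
By (K4), represent $x$ by a $*$-homomorphism
$(\varphi_l)_l:qB\to c_0(B\otimes\K)$. Each $\varphi_l:qB\to B\otimes\K$ is a
$KK$-equivalence, and $\|\varphi_l(a)\|\to0$ for every $a\in qB$.

(1). \textit{If $y\in KK(B,c_0(B))$ and $\pi_k\circ y=0$ for all $k$, then
$y=0$.}

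By (K2), the map $c_0(qB)\to c_0(B)$ induced by $\varepsilon$ is a
$KK$-equivalence. So $y$ corresponds to a class $y'\in KK(B,c_0(qB))$, whose
coordinates also vanish. Represent $y'$ by
$$
\psi=(\psi_k)_k:qB\to c_0(qB\otimes\K).
$$
By (K4), each $\psi_k$ is null-homotopic. Choose $*$-homomorphisms
$h_k:qB\to C([0,1],qB\otimes\K)$ with $h_k(a)(0)=0$ and
$h_k(a)(1)=\psi_k(a)$.

The contractions $\varphi_l\otimes\id_\K$ tend to zero pointwise, hence
uniformly on compact subsets of $qB\otimes\K$. Let $(a_i)$ be dense in $qB$,
and choose $l(k)$ such that
$$
\sup_t\|(\varphi_{l(k)}\otimes\id)(h_k(a_i)(t))\|\le1/k\qquad(i\le k).
$$
The $*$-homomorphism
$$
\Theta=\bigoplus_k\varphi_{l(k)}\otimes\id:\
c_0(qB\otimes\K)\to c_0(B\otimes\K\otimes\K)
$$
is a $KK$-equivalence by (K2). By the choice of $l(k)$, the maps
$(\varphi_{l(k)}\otimes\id)\circ h_k$ assemble to a $*$-homomorphism from $qB$
to $C([0,1],c_0(B\otimes\K\otimes\K))$. It is a homotopy from $0$ to
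$\Theta\circ\psi$. Hence $y'=0$, and so $y=0$.

(2). \textit{An Eilenberg swindle.}

Let $\iota:B\to c_0(B)$ be the inclusion of the first coordinate, and let
$t(b_1,b_2,\dots)=(0,b_1,b_2,\dots)$. All coordinates of
$x-t\circ x-\iota$ vanish, so $x=t\circ x+\iota$ by (1).

Let $\mu:c_0(B)\to B\otimes\K$ be the diagonal embedding. Its restriction to
each summand has class $1_B$. Hence $\mu\circ\iota=1_B$, and
$\mu\circ t=\mu$ in $KK$ by (K2). Therefore $\mu\circ x=\mu\circ x+1_B$.
\end{proof}

\begin{proposition}\label{slices}
Let $B$ and $D$ be separable, and let $\rho_n:D\to M_{d_n}$ be
$*$-homomorphisms. Suppose that for every $\alpha\in\{0,1\}^\N$ there is
$y_\alpha\in KK(B,B\otimes D)$ with
$$
y_\alpha(n)=\alpha(n)\,1_B\qquad(n\in\N).
$$
Then $1_B=0$.
\end{proposition}

\begin{proof}
By Lemma \ref{one} there are an object $(\E,\sigma)$ of $Rep(B,B\otimes D)$
and unitaries $U_\alpha\in D_\sigma$ with $[U_\alpha]=y_\alpha$. Put
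$$
f_\alpha(b)=U_\alpha\sigma(b)U_\alpha^*-\sigma(b)\in\K(\E).
$$
These are linear maps of norm at most $2$ between two separable Banach
spaces. Such maps form a separable metrizable space under pointwise
convergence. There are uncountably many indices $\alpha$, so we can find
$\alpha$ and a sequence $\alpha_k\ne\alpha$ with $f_{\alpha_k}\to f_\alpha$
pointwise.

The unitaries $W_k=U_\alpha^*U_{\alpha_k}\in D_\sigma$ then satisfy
\begin{equation}\label{small}
[W_k]=y_{\alpha_k}-y_\alpha,\qquad
\|W_k\sigma(b)-\sigma(b)W_k\|=\|f_{\alpha_k}(b)-f_\alpha(b)\|\to0.
\end{equation}

Choose $n_k$ with $\alpha_k(n_k)\ne\alpha(n_k)$. The algebra $B\otimes D$
acts by compact operators on the Hilbert $B$-module $B^{d_{n_k}}$ through
$\id\otimes\rho_{n_k}$. Tensoring with this module is a $*$-functor
$$
Rep(B,B\otimes D)\to Rep(B,B).
$$
It does not increase norms, it preserves compactness, and on $KK$-classes it
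takes the $n_k$-th slice. Let $(\E_k,\sigma_k)$ and $W_k'$ be the images of
$(\E,\sigma)$ and $W_k$. Then $[W'_k]=\pm1_B$. Replacing $W'_k$ by its adjoint
where necessary, we get $[W'_k]=1_B$ for all $k$.

The $c_0$-sum $\mathcal F$ of the $\E_k$ is a countably generated Hilbert
$c_0(B)$-module, and $\K(\mathcal F)$ is the $c_0$-sum of the $\K(\E_k)$. By
\eqref{small}, the unitary $\bigoplus_kW'_k$ commutes with
$\bigoplus_k\sigma_k$ modulo $\K(\mathcal F)$. It is thus an endomorphism of
an object of $Rep(B,c_0(B))$. Every coordinate of its class is $1_B$, and
Lemma \ref{swindle} applies.
\end{proof}

\section{Construction of the extension}\label{con}

Let $\Gamma$ be a discrete group with property (T). Let $V_1,V_2,\dots$ be
pairwise inequivalent irreducible unitary representations of $\Gamma$, of
finite dimensions $d_n$. For instance, take $\Gamma=SL_3(\Z)$ \cite{bhv}, and
let $V_n$ be the space of functions with sum zero on the projective plane over
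the $n$-th prime field. The action on that plane is doubly transitive, so
$V_n$ is irreducible, and the dimensions are distinct.

Let $u$ be a homomorphism from $\Gamma$ to the unitary group of a unital
$C^*$-algebra. By property (T), the average of $u$ over a finite symmetric
generating set has spectrum in $[-1,1-\epsilon]\cup\{1\}$ for some
$\epsilon>0$. Its spectral projection at $1$ is the \emph{Kazhdan projection}
of $u$. It lies in the $C^*$-algebra generated by $u(\Gamma)$ and is natural
for unital $*$-homomorphisms. In any representation on a Hilbert space it is
the projection onto the invariant vectors.

\subsection{On a unitary with infinitely many indices}

Put $H_n=V_n\otimes\ell^2$, and let $s_0$ be the unilateral shift on
$\ell^2$. In $\prod_n\mathcal L(H_n)$ consider the elements
$$
\pi(g)=(V_n(g)\otimes1)_n,\qquad s=(1\otimes s_0)_n,
$$
and the ideal $I=\bigoplus_n\K(H_n)$. Let $T$ be the $C^*$-algebra generated
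by $\pi(\Gamma)$, $s$ and $I$, and put $A=T/I$. Both algebras are separable
and unital.

The group $K_0(I)$ is free abelian on the classes $e_n$ of rank one
projections in $\K(H_n)$. Let $\partial:K_1(A)\to K_0(I)$ be the index map.

Let $D\subset\prod_n\mathcal L(\overline V_n)$ be the $C^*$-algebra generated
by the unitaries $\delta(g)=(\overline V_n(g))_n$, where $\overline V_n$ is
the conjugate representation. Let
$\rho_n:D\to\mathcal L(\overline V_n)=M_{d_n}$ be the coordinate maps.

\begin{lemma}\label{unitary}
There is a unitary $w\in A\otimes D$ whose slices
$w_n=(\id\otimes\rho_n)(w)$ satisfy $\partial[w_n]=-e_n$ for all $n$.
\end{lemma}

\begin{proof}
Let $\Pi\in T\otimes D$ be the Kazhdan projection of
$g\mapsto\pi(g)\otimes\delta(g)$. It commutes with $s\otimes1$. Hence
$$
v=(s\otimes1)\Pi+1-\Pi
$$
is an isometry, and $1-vv^*=((1-ss^*)\otimes1)\Pi$.

The slice $(\id\otimes\rho_n)(\Pi)$ projects onto the invariant vectors in
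$\bigoplus_mV_m\otimes\ell^2\otimes\overline V_n$. By Schur's lemma these lie
in the summand $m=n$. There they form the subspace $\Omega_n\otimes\ell^2$,
where $\Omega_n$ spans the invariant line in $V_n\otimes\overline V_n$.

Thus $v_n=(\id\otimes\rho_n)(v)$ is the unilateral shift on this subspace and
the identity on its complement. In particular $1-v_nv_n^*$ is a rank one
projection in $\K(H_n)\otimes M_{d_n}\subset I\otimes M_{d_n}$.

Let $w$ be the image of $v$ in $A\otimes D$. It is an isometry, and we have
just seen that all slices of $1-ww^*$ vanish. The representation
$\bigoplus_n\rho_n$ of $D$ is faithful, so the maps $\id\otimes\rho_n$
separate the points of the \emph{minimal} tensor product $A\otimes D$. Hence
$ww^*=1$. Finally,
$$
\partial[w_n]=[1-v_n^*v_n]-[1-v_nv_n^*]=-e_n.\qedhere
$$
\end{proof}

\subsection{On the algebra $Z$}

Put
$$
Y=SA,\qquad M=\{f\in CT:f(1)\in I\}.
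$$
Let $\ev:M\to I$ be evaluation at $1$, and let $p:M\to Y$ be induced by the
quotient map $T\to A$. The map $p$ is surjective and its kernel is $CI$.

We define $Z$ to be the mapping cone of $p$:
$$
Z=\{(f,g)\in M\oplus CY:g(1)=p(f)\}.
$$
The projection $Z\to CY$ is surjective with kernel $CI$. This is the sequence
\eqref{ext}.

Let $\theta:K_1(X)\to K_0(SX)$ be the suspension isomorphism. Put
$$
\omega=\theta[w]\in K_0(Y\otimes D),\qquad
\omega_n=(\id\otimes\rho_n)\circ\omega=\theta[w_n]\in K_0(Y).
$$

\begin{lemma}\label{lift}
For every $n$ there is $u_n\in K_0(M)$ with $p\circ u_n=\omega_n$ and
$\ev\circ u_n=-e_n$.
\end{lemma}

\begin{proof}
Put $d=d_n$ and $P_0=1_d\oplus0_d$. Choose a path of unitaries in $M_{2d}(A)$
from $1$ to $w_n\oplus w_n^*$. Lift it to a path of unitaries $z_t$ in
$M_{2d}(T)$ with $z_0=1$.

The path $P(t)=z_tP_0z_t^*$ satisfies $P(0)=P_0$ and
$P(1)-P_0\in M_{2d}(I)$. So $u_n=[P]-[P_0]$ is an element of $K_0(M)$. Its
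image under $p$ is $\theta[w_n]$, by the definition of $\theta$. Its image
under $\ev$ is $\partial[w_n]$, by the definition of the index map. Now apply
Lemma \ref{unitary}.
\end{proof}

\section{Transfer property of $KK(Y\omax B,B)$}\label{tra}

A Fredholm module can be tensored minimally with any $C^*$-algebra. This
allows us to pair it with the class $\omega$ itself, and not only with the
slices of $\omega$.

\begin{lemma}\label{transfer}
For every $z\in KK(Y\omax B,B)$ there is $\tau(z)\in KK(B,B\otimes D)$ whose
slices are
$$
\tau(z)(n)=z\circ(\omega_n\otimes1_B)\qquad(n\in\N).
$$
\end{lemma}

\begin{proof}
There is a $*$-homomorphism
$$
j_D:(Y\otimes D)\omax B\to(Y\omax B)\otimes D,\qquad
y\otimes c\otimes b\mapsto y\otimes b\otimes c.
$$
Indeed, represent $Y\omax B$ and $D$ faithfully and nondegenerately on Hilbert
spaces $L_1$ and $L_2$. This gives commuting representations of $Y\otimes D$
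and $B$ on $L_1\otimes L_2$. The map $j_D$ is natural in $D$, and $j_{M_d}$ is
the canonical isomorphism.

Using (K3) for $-\omax B$ in the right factor and for $-\otimes D$ in the left
factor, put
$$
\tau(z)=(z\otimes1_D)\circ j_D\circ(\omega\otimes1_B).
$$
By (K3) and the naturality of $j$,
$$
(\id\otimes\rho_n)\circ\tau(z)
=(z\otimes1_{M_{d_n}})\circ j_{M_{d_n}}\circ
\bigl(((\id\otimes\rho_n)\circ\omega)\otimes1_B\bigr).
$$
Under the identification of $M_{d_n}$ with $\C$, the right hand side is
$z\circ(\omega_n\otimes1_B)$.
\end{proof}

For $\alpha\in\{0,1\}^\N$ let $\chi_\alpha:I\to\K(\bigoplus_nH_n)$ be the
$*$-homomorphism $(x_n)_n\mapsto\bigoplus_n\alpha(n)x_n$. Put
$$
\xi_\alpha=-\,\chi_\alpha\circ\ev\in KK(M,\C).
$$
By Lemma \ref{lift},
\begin{equation}\label{pattern}
\xi_\alpha\circ u_n=\alpha(n)\in\Z=KK(\C,\C).
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}]
(1). The natural map from $Z\omax B$ to the mapping cone of
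$$
p\otimes\id:M\omax B\to Y\omax B
$$
is an isomorphism, since both algebras are extensions of $M\omax B$ by
$S(Y\omax B)$. Suppose that $KK(Z\omax B,B)=0$. By (K1), for every $\alpha$
there is $z_\alpha\in KK(Y\omax B,B)$ with
$$
z_\alpha\circ(p\otimes\id)=\xi_\alpha\otimes1_B.
$$
By Lemma \ref{transfer}, Lemma \ref{lift} and \eqref{pattern},
$$
\tau(z_\alpha)(n)
=z_\alpha\circ(p\otimes\id)\circ(u_n\otimes1_B)
=(\xi_\alpha\circ u_n)\otimes1_B
=\alpha(n)\,1_B.
$$
Proposition \ref{slices} gives $1_B=0$, that is, $KK(B,B)=0$.

(2). Consider the homomorphism
$$
K^0(M)\to\Z^\N,\qquad\xi\mapsto(\xi\circ u_n)_n.
$$
Its image is uncountable by \eqref{pattern}. On an element $z\circ p$ with
$z\in K^0(Y)$ its value is $(z\circ\omega_n)_n$. By Lemma \ref{transfer} this
is the sequence of slices of $\tau(z)\in K_0(D)$. Since $K_0(D)$ is countable,
only countably many such sequences occur.

Hence the cokernel of $K^0(Y)\to K^0(M)$ is uncountable. By (K1) this cokernel
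embeds in $K^0(Z)$.
\end{proof}

\section{On the index homomorphism and on inductive limits}\label{ind}

We keep the notation of Section \ref{con} and prove the two parts of Theorem
\ref{C}.

\subsection{On the index homomorphism of $C^*(\Gamma)$}

Replacing $B$ by $SB$ if necessary, we may assume that $j=0$. A $KK$-class and
its image in $E$-theory induce the same map on $K$-theory, so it is enough to
consider $E$-theory.

Put $G=K_0(C^*(\Gamma))$. Let $P\in C^*(\Gamma)\omax D$ be the Kazhdan
projection of $g\mapsto g\otimes\delta(g)$, and let $p_n\in G$ be the class of
$(\id\otimes\rho_n)(P)$. For $z\in E(C^*(\Gamma),B)$, (K3) gives
$$
z\circ p_n=(\id\otimes\rho_n)\circ(z\otimes1_D)\circ[P].
$$
The element $(z\otimes1_D)\circ[P]$ lies in the countable group
$K_0(B\omax D)$. So only countably many sequences $(z\circ p_n)_n$ occur.

It remains to find uncountably many sequences $(h(p_n))_n$ with
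$h\in\mathrm{Hom}(G,K_0(B))$. The representation $V_k$ induces a homomorphism
$m_k:G\to\Z$. By Schur's lemma, $m_k(p_n)=1$ for $k=n$ and $m_k(p_n)=0$
otherwise. The nonzero group $K_0(B)$ contains either $\Z/\ell$, for some
prime $\ell$, or $\Z$.

\textit{The case of $\Z/\ell$.} The $p_n$ are linearly independent in the
vector space $G/\ell G$. So the values $h(p_n)\in\Z/\ell$ can be prescribed
arbitrarily.

\textit{The case of $\Z$.} Let $G_0$ be the image of $(m_k)_k:G\to\Z^\N$. It
is a countable subgroup of $\Z^\N$, and hence free abelian \cite{spe}. Fix a
basis $(b_i)$ of $G_0$, with coordinate functionals $b_i^*$.

The images $\bar p_n\in G_0$ are linearly independent, so together they
involve infinitely many basis elements. We can therefore choose $n_k$ and
$i_k$ inductively so that
$$
b_{i_k}^*(\bar p_{n_k})\ne0,\qquad
b_{i_k}^*(\bar p_{n_l})=0\quad(l<k).
$$
The $i_k$ are distinct. For $\alpha\in\{0,1\}^\N$, the sum
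$h_\alpha=\sum_k\alpha(k)\,b_{i_k}^*$ is thus finite on each element, and it
defines a homomorphism $G\to G_0\to\Z$. If $\alpha$ and $\beta$ first differ
at $k$, then $h_\alpha(p_{n_k})\ne h_\beta(p_{n_k})$. This proves Theorem
\ref{C}(1). \qed

\subsection{On the Milnor sequence}

Put $I_N=\bigoplus_{n\le N}\K(H_n)$ and $T_N=T/I_N$. Then
$A=\varinjlim T_N$.

The $n$-th coordinate of an element of $T$ lies in
$M_{d_n}\otimes\mathcal T$, where $\mathcal T$ is the Toeplitz algebra. For
$n\le N$ its symbol gives a $*$-homomorphism
$$
\gamma_{n,N}:T_N\to M_{d_n}\otimes C(S^1).
$$
Let $t_n\in K^1(M_{d_n}\otimes C(S^1))$ be the class of the Toeplitz
extension, normalized so that its pairing with a unitary is the Fredholm index
of a lift. For $\alpha\in\{0,1\}^\N$ put
$$
\eta_N=\sum_{n\le N}\alpha(n)\,\gamma_{n,N}^*(t_n)\in K^1(T_N).
$$

The composite of $T_N\to T_{N+1}$ with $\gamma_{N+1,N+1}$ factors through
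$M_{d_{N+1}}\otimes\mathcal T$. The pull-back of the Toeplitz extension to
that algebra splits, so $t_{N+1}$ pulls back to zero. Hence $\eta_{N+1}$
restricts to $\eta_N$, and $(\eta_N)_N$ is an element of
$\varprojlim K^1(T_N)$.

Suppose that this element comes from $\eta\in K^1(A)$. For $N\ge n$ the
isometry $v_n$ from the proof of Lemma \ref{unitary} becomes a unitary over
$T_N$, which maps to $w_n$. The $n$-th coordinate of $v_n$ has index $-1$, and
its other coordinates equal $1$. Therefore
$$
\langle\eta,[w_n]\rangle=-\alpha(n)\qquad(n\in\N).
$$
By (K3), these integers are the slices of the pairing of $\eta\otimes1_D$ with
$[w]$, which lies in the countable group $K_0(D)$. So $\eta$ can exist for at
most countably many $\alpha$. This proves Theorem \ref{C}(2). \qed

\end{document}
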